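\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage{hyperref}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\Qpbar}{\overline{\Q}_p}
\newcommand{\Fpbar}{\overline{\F}_p}
\newcommand{\rhobar}{\bar\rho}
\newcommand{\epsbar}{\bar\epsilon}
\newcommand{\sbar}{\bar s}
\newcommand{\tbar}{\bar t}
\newcommand{\st}{\mathrm{st}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gal}{Gal}
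\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Art}{Art}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\wt}{wt}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[Irreducibility of automorphic Galois representations]{Irreducibility of
automorphic Galois representations of $\GL(n)$ for all but finitely many primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $p$-adic Galois representations attached to a regular algebraic
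cuspidal automorphic representation of $\GL_n$ over a totally real or CM field are
irreducible for all but finitely many $p$. The dimension and the weight are arbitrary,
and no form of self-duality is assumed. If $n$ is a prime or $4$, and the automorphic
representation is not essentially self-dual, we obtain irreducibility for every $p$.
The main step is a potential automorphy theorem for Fontaine--Laffaille
representations whose reduction may be reducible.
\end{abstract}
\maketitle

\section{Introduction}\subsection{}
Let $F$ be a totally real or CM field, and let $\pi$ be a regular algebraic cuspidal
automorphic representation of $\GL_n(\A_F)$. For each prime $p$ and each
$\iota:\Qpbar\cong\C$ there is an associated semisimple Galois representation
$r_\iota(\pi)$, which is expected to be irreducible. Most of the known cases with $n>2$
require $\pi$ to be polarizable. For such $\pi$, irreducibility holds for all $p$ if
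some finite component of $\pi$ is square-integrable \cite{TY}, for a density one set of
$p$ if the weight is extremely regular \cite{BLGGT}, and for a set of positive density
in general \cite{PT}. Calegari and Gee \cite{CG} obtained density one for essentially
self-dual $\pi$ over totally real fields with $n\le5$. (Their passage to all $p$ for
$n=4,5$ is withdrawn in the erratum.) For polarizable $\pi$ with $n\le6$, Xia
\cite{Xia} obtained density one and Hui \cite{Hui23} all but finitely many $p$. Feng
and Whitmore \cite{FW} obtained density one for infinitely many $n$, and there are
further results in dimensions $7$ and $8$ in \cite{Dai,Lee}. Without a polarization,
the cases $n=3$ and $n=4$ over totally real fields are due to B\"ockle and Hui
\cite{BH} and to Shavali \cite{Sha}.

In this paper we show that \emph{for every $F$, $n$ and $\pi$ as above,
$r_\iota(\pi)$ is irreducible for all but finitely many $p$ and all $\iota$}
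(Theorem~\ref{thm:main}). When $n$ is a prime or $4$ and $\pi$ is not essentially
self-dual, there are no exceptional primes (Theorem~\ref{thm:all}).

As in \cite{BLGGT} and \cite{CG}, the aim is to prove that the constituents of
$r_\iota(\pi)$ are potentially automorphic. For large $p$ they are
Fontaine--Laffaille. However, they need not be polarizable or ordinary, their
Hodge--Tate weights are not known to be symmetric, and their reductions are known to be
irreducible only for a density one set of $p$. The work of Qian \cite{Qian} provides an
automorphic representation $\rho_0$ congruent to the representation $\rho_1$ that we
want, but of another weight and level. We pass from $\rho_0$ to $\rho_1$ inside a
patched deformation space, by way of a point $y$ with values in $k[[T]]$, where $k$ is
a finite field. There are three steps.

In Section~\ref{sec:local} we choose $y$ locally at $p$, after a form of Harris's
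tensor product trick. It is a point at the boundary of weight space, of the kind
studied in \cite{Bel2}. The $U_p$-operators are invertible at $y$, although neither
$\rho_0$ nor $\rho_1$ is ordinary, so Hida's argument for independence of the weight
applies there. In Section~\ref{sec:family} we join $y$ globally to $\rho_0$ and to
$\rho_1$. We find an approximate family by solving an embedding problem, and correct it
by Newton's method, allowing ramification at Taylor--Wiles primes. The use of a Selmer
group of bounded exponent for this purpose is close in spirit to \cite{FKP}. In
Section~\ref{sec:lifting} we patch, with a level structure that keeps the complexes of
bounded rank even when Frobenius has repeated residual eigenvalues. The idea of
localizing at a one-dimensional prime of characteristic $p$ is due to Skinner and Wiles
\cite{SW}; see \cite{Pan,Tho} for other ways around residual reducibility in dimension
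two. The patching of complexes is that of Calegari and Geraghty \cite{CGer}, and we use
Taylor's Ihara avoidance \cite{Tay} in the form given in \cite{ACC}. We depend in an
essential way on the local-global compatibility results in the recent preprints
\cite{AHTW1,AHTW2,Hev}.

We do not prove the full conjecture, which allows no exceptional primes. The potential
automorphy theorem (Theorem~\ref{thm:pa}) needs the Fontaine--Laffaille condition and a
suitable scalar in the residual image, and we can verify these only for large $p$. Nor
can the remaining primes be reached in general by comparing formal characters, since
these do not distinguish $\mathrm{Sp}_4$ from $\SL_2\times\SL_2$.

\section{Preliminaries}\subsection{}
Our CM fields are totally imaginary, and $F^+$ is the maximal totally real subfield of
$F$. The cyclotomic character $\epsilon$ has Hodge--Tate weight $-1$, and $\Art$ sends
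uniformizers to geometric Frobenius elements. We write $\cO$ for the ring of integers
of a finite extension $E/\Q_p$, with uniformizer $\varpi$ and residue field $k$, and we
enlarge $E$ when necessary. A bar over a global representation denotes its
semisimplified reduction. A representation is \emph{strongly irreducible} if it is
irreducible on every open subgroup.

For $F$ a CM field, the representations $r_\iota(\pi)$ of \cite{HLTT,Sch15} have the
following properties.
\begin{itemize}
\item They form a compatible system over a number field \cite{Clo}.
\item They are de Rham, with distinct Hodge--Tate weights determined by $\pi_\infty$,
and are crystalline at $v|p$ if $\pi_v$ is unramified \cite[\S1.2]{AHTW1}.
\item At every finite place they satisfy local-global compatibility up to
semisimplification \cite{Var,AHTW1}.
\end{itemize}
A representation is \emph{automorphic} if it is of the form $r_\iota(\pi)$. If $F'/F$
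is a solvable CM extension and $\rho|_{G_{F'}}$ is irreducible, then $\rho$ is
automorphic if and only if $\rho|_{G_{F'}}$ is \cite[Proposition~6.5.13]{ACC}.

For potentially crystalline representations of open subgroups of $G_{\Q_p}$, we write
$\rho\sim\rho'$ if, over some finite extension, they have trivial reduction and lie on
a common component of a crystalline lifting ring. By \cite[\S1.4]{BLGGT} this is an
equivalence relation, compatible with direct sums and tensor products. Characters with
the same weights are equivalent. If $K/\Q_p$ is unramified, a crystalline
representation of $G_K$ with distinct weights in $[0,p-2]$ is equivalent to a sum of
crystalline characters of an unramified extension of $K$.

\subsection{Auxiliary extensions}
An \emph{auxiliary extension} of a CM field $F$ is a field $FL$, where $L/\Q$ is finite
Galois, totally real or CM, and linearly disjoint from a number field which may be
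prescribed in advance. There are solvable auxiliary extensions with arbitrarily large
completions at finitely many given primes \cite[Lemma~4.1.2]{CHT}. A compact $p$-adic
Lie group has open Frattini subgroup. So we may, and always do, arrange that an
auxiliary extension does not change the image of the direct sum of $\epsilon$ and the
representations under discussion.

\begin{defn}
Let $\widetilde F$ be the Galois closure of $F$ over $\Q$. A \emph{homothety} for
$\rhobar:G_F\to\GL_n(\Fpbar)$ is an element $\sigma\in G_{\widetilde F}$ such that
$\rhobar(g\sigma g^{-1})$ is scalar for all $g\in G_\Q$. Its \emph{order} is the order
of $\epsbar(\sigma)$.
\end{defn}

A homothety can be adjusted to be a homothety over an auxiliary extension, without
changing these scalars or $\epsbar(\sigma)$. The same holds for a layer of the
cyclotomic $\Z_p$-extension, by raising $\sigma$ to a suitable power of $p$.

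\subsection{The Jacobian criterion}
Let $B$ be a complete Noetherian local $\cO$-algebra with residue field $k$. Let $y$ be
a local homomorphism from $B$ to $\cO$ or $k[[T]]$, and let $\kappa$ be the fraction
field of the target. We write $B_y$ for the localization at $\ker y$, and $\Der$ for
continuous derivations. The \emph{dimension} of a closed subset of $\Spec B_y$ will
mean that of its closure in $\Spec B$. An irreducible subset is \emph{horizontal} if
its generic point has characteristic zero, and \emph{vertical} otherwise.

\begin{lem}\label{lem:jac}
Let $R\to B$ be a map of such rings, with $\dim_\kappa\Der_R(B,\kappa)\le g$. Then $B$
is a quotient of a complete local $R$-algebra $B'$ such that $R\to B'_y$ is regular,
and such that for each prime $\p$ of $R$ all components of $\Spec B'_y/\p B'_y$ have
dimension $\dim R/\p+g$. If $y$ lies over the closed point of $R$ and $R/\p$ is
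geometrically irreducible, then $\Spec B'_y/\p B'_y$ is irreducible.
\end{lem}

\begin{proof}
Write $B$ as a quotient of $R[[x_1,\dots,x_{g+r}]]$. The kernel contains
$f_1,\dots,f_r$ whose differentials are independent at $y$. Put
$B'=R[[x]]/(f_1,\dots,f_r)$. The map $R\to R[[x]]$ is regular, and the first assertion
follows from the Jacobian criterion applied to its geometric fibres. For the second,
the normalization $\widetilde R$ of $R/\p$ is local with residue field $k$. Hence
$\widetilde R\otimes_RB'_y$ is normal and local, so it is a domain.
\end{proof}

\section{Boundary points of crystalline deformation rings}\label{sec:local}
\subsection{}
In this section we construct points of characteristic $p$ at which crystalline
deformation spaces of different weights meet. Let $p>2$ and $n\ge2$. Let $K/\Q_p$ be
finite, with uniformizer $\varpi_K$, and let $R^\square$ be the lifting ring of some
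$\rhobar:G_K\to\GL_n(k)$. Put
\[d=d_K=n^2+[K:\Q_p]\,n(n-1)/2.\]
A \emph{type} $h$ is a collection of integers $h_{\tau,1}<\dots<h_{\tau,n}$ for each
$\tau:K\hookrightarrow E$. A \emph{refinement} of a semistable lift $\rho$ with weights
$h$ is an ordering $\phi_1,\dots,\phi_n$ of the eigenvalues of the linearized Frobenius
on $D_\st(\rho)$. It determines characters of $K^\times$, and numbers,
\[\delta_i(x)=\phi_i^{\mathrm{val}_K(x)}\prod_\tau\tau(x)^{-h_{\tau,i}},\qquad
U_i=(\delta_1\cdots\delta_i)(\varpi_K).\]
The $U_i$ are integral by weak admissibility, and $U_n=\det\rho(\Art\varpi_K)$. We
consider only refinements for which $U_1,\dots,U_{n-1}$ are non-units. Write
$R^\square[[U]]$ for the completion of $R^\square[U_1,\dots,U_n]$ at the corresponding
maximal ideal. Let
\[X^h\subset X^h_\st\subset\Spec R^\square[[U]]\]
be the reduced Zariski closures of the refined crystalline, respectively semistable,
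lifts.

By \cite{Kis08}, the crystalline and semistable lifting rings are $\cO$-flat of pure
dimension $1+d$, and the characteristic polynomial of Frobenius is defined over their
generic fibres. The $U_i$ are bounded functions on the finite flat cover which splits
this polynomial, so they are integral over these rings. Therefore $X^h$ and $X^h_\st$
have pure dimension $1+d$, and their $\Qpbar$-points are exactly the refined lifts.
Each component of $X^h$ maps onto a component of the crystalline lifting ring. Moreover
$X^h[1/p]$ is normal. Indeed, at closed points the generic fibre of the crystalline
ring is formally smooth over the stack of conjugacy classes of the linearized
Frobenius, and the variety of invertible matrices with an ordering of their eigenvalues
is normal.

Restriction to a finite extension $L/K$ gives a map $X^h\to X^h_L$, which replaces
$\delta_i$ by $\delta_i\circ N_{L/K}$. We say that a statement holds for \emph{large}
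$L$ if it holds for all $L$ containing some fixed finite extension. For large $L$, both
$\rhobar$ and $\epsbar$ are trivial on $G_L$, and the characters
$\delta_i\circ N_{L/K}$ are trivial modulo $\varpi$ on $\cO_L^\times$.

\begin{defn}
A \emph{boundary point} is a local homomorphism $y:R^\square[[U]]\to k[[T]]$ with
$y(U_i)\ne0$ for all $i$. Put $a_i=\ord_T y(U_i/U_{i-1})$, where $U_0=1$. We call $y$
\emph{general} if the $a_i$ are distinct and, for each $i$, the only subset $J$ of size
$i$ with $\sum_{j\in J}a_j=a_1+\dots+a_i$ is $\{1,\dots,i\}$. We call $y$ \emph{very
general} if in addition $\sum_{j\in J}a_j\ne0$ for all non-empty proper subsets $J$.
\end{defn}

These properties are preserved by restriction, and they are automatic if $n=2$.

\subsection{Triangulations}
We use the following results of Bellovin \cite{Bel1,Bel2}. They apply over
pseudoaffinoid algebras. These include $\kappa=k((T))$, the dual numbers
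$\kappa[\varepsilon]$, and the rings of functions on affinoid neighbourhoods of a
boundary point in the analytic locus of $\Spa R^\square[[U]]$. A representation of
$G_K$ has an associated $(\varphi,\Gamma)$-module $D$ over the Robba ring $\cR$, with
the same cohomology, compatibly with tensor products and base change. Characters
$\delta$ of $K^\times$ give pairwise non-isomorphic modules $\cR(\delta)$ of rank one.
The cohomology of a $(\varphi,\Gamma)$-module is computed by a perfect complex in
degrees $[0,2]$, compatibly with base change. Tate duality and the Euler characteristic
formula hold.

Over $\kappa$, a non-zero map $\cR(\delta)\to D$ vanishes nowhere near the boundary of
the annulus. To see this, note that its zeros form a discrete set which is stable under
$\Gamma$, so each zero has an open stabilizer. But evaluation at a point embeds the
field of norms into $\bar\kappa$, and no open subgroup of $\Gamma$ acts trivially on
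the field of norms. In particular $H^0(\cR(\delta))=0$ unless $\delta=1$.

Call $(D,\delta_1,\dots,\delta_n)$ over a field \emph{flagged} if there are non-zero
maps $\cR(\delta_1\cdots\delta_i)\to\wedge^iD$, $1\le i\le n$, which satisfy the
Pl\"ucker relations. A refined crystalline representation is flagged, as one sees from
a Frobenius-stable flag in $D_{\mathrm{cris}}$. In characteristic $p$, a flagged module
has a filtration with graded pieces $\cR(\delta_i)$, by the last paragraph. The next
argument is a variant of the interpolation of triangulations in \cite{KPX,Bel2}.

\begin{lem}\label{lem:flag}
Let $y$ be a boundary point. Let $\cA$ be the ring of a reduced closed subspace,
containing $y$, of an affinoid neighbourhood of $y$ on which the $U_i$ are invertible.
Let $\delta_i:K^\times\to\cA^\times$ be characters with
$\delta_i(\varpi_K)=U_i/U_{i-1}$, whose values on $\cO_K^\times$ come from
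$\cO^\times$. Suppose that the flagged closed points are Zariski dense. Then every
closed point is flagged. If $y$ is general, then $\dim_\kappa\Der_\cO(\cA,\kappa)\le d$.
\end{lem}

\begin{proof}
After any base change, $H^0(\wedge^iD\otimes(\delta_1\cdots\delta_i)^{-1})$ is the
kernel of a fixed map of finite projective $\cA$-modules. The Pl\"ucker relations are
given by cup products. So tuples of lines satisfying them are classified by a
projective $\cA$-scheme $P$. Its image is closed and dense, which proves the first
claim.

If $y$ is general, each of these spaces $H^0$ is a line at $y$. Hence $P\to\Spec\cA$ is
a closed immersion near $y$, and so an isomorphism there, as $\cA$ is reduced. A
derivation therefore gives a lift of $\rho_y$ to $\kappa[\varepsilon]$ to which the
triangulation lifts, with unramified deformations of the $\delta_i$. Let
$\mathfrak n\subset\mathfrak b\subset\End D_y$ be the strictly triangular and the
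triangular endomorphisms. Since the $a_i$ are distinct, $H^0(\mathfrak n)$,
$H^2(\mathfrak n)$ and $H^0(\End D_y/\mathfrak b)$ vanish. Thus
$h^1(\mathfrak n)=d-n^2$, and the derivation is determined by the lift of $\rho_y$. Let
$H\subset H^1(\mathfrak b)$ consist of the classes with unramified diagonal. From the
exact sequence
\[0\to H^0(\mathfrak b)\to\kappa^n\to H^1(\mathfrak n)\to H\to\kappa^n\]
we get $\dim H\le h^1(\mathfrak n)+h^0(\mathfrak b)$. So our lifts lie in a space of
dimension at most $n^2-h^0(\End D_y)+\dim H\le d$.
\end{proof}

\begin{prop}\label{prop:smooth}
Let $y$ be a general boundary point of $X^h$.
\begin{enumerate}
\item Near $y$ we have $X^h_\st=X^h$, and the space of $\cO$-derivations at $y$ has
dimension at most $d$. Both $X^h$ and its special fibre have a unique component through
$y$.
\item Suppose that $y$ also lies on $X^{h'}$, and that $h$ and $h'$ give the same
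characters $\delta_i|_{\cO_K^\times}$ modulo $\varpi$. Then the special fibres of $X^h$
and $X^{h'}$ have the same component through $y$.
\item If $y$ is very general, $\rho_y$ is absolutely irreducible on every open subgroup
of $G_K$.
\end{enumerate}
\end{prop}

\begin{proof}
On a component of $X^h_\st$ which is not crystalline, there is an identity
$\delta_i(\varpi_K)=c\,\delta_j(\varpi_K)$ with $i\ne j$ and $c\in E^\times$. If this
component contained $y$, then $c$ would be a unit and $a_i=a_j$. So $X^h_\st=X^h$ near
$y$. Since $X^h$ is $\cO$-flat, its points of characteristic zero are dense near any
boundary point, and Lemma~\ref{lem:flag} applies. Together with Lemma~\ref{lem:jac} for
$R=\cO$, it gives (1).

It also shows that all boundary points of $X^h$ and $X^{h'}$ are flagged. So we can
apply Lemma~\ref{lem:flag} to the reduced union of the two special fibres. This union
has pure dimension $d$, and is therefore irreducible near $y$. This gives (2).

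The determinant of a subrepresentation of $\rho_y|_{G_L}$ maps non-trivially to a
graded piece of an exterior power of $D_y$. Hence it equals
$\prod_{j\in J}\delta_j\circ N_{L/K}$, where $|J|$ is the dimension of the
subrepresentation. Its values are units, so $\sum_{j\in J}a_j=0$. This gives (3).
\end{proof}

\subsection{Fontaine--Laffaille families}\label{ss:FL}
Suppose that $K$ is unramified, that $\varpi_K=p$, and that the weights $h$ lie in
$[0,p-2]$. Fontaine--Laffaille theory (see \cite[\S2.4.1]{CHT}) attaches a
representation $\rho_g$ to each tuple $g=(g_\tau)_\tau$ of invertible matrices over a
complete local $\cO$-algebra. At points of characteristic zero $\rho_g$ is crystalline,
and its linearized Frobenius is the product, in cyclic order, of the matrices
$g_\tau\diag(p^{h_{\tau,1}},\dots,p^{h_{\tau,n}})$. Sums of characters correspond to
monomial matrices.

Let $\Delta_i$ denote the leading principal minor of size $i$. Fix a tuple $\bar g$
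over $k$ with $\prod_\tau\Delta_i(\bar g_\tau)=0$ for $0<i<n$, and let $B$ be the power
series ring which classifies its lifts. Over the completion of $B_{(\varpi)}$, the
Newton and Hodge polygons of Frobenius agree. If we order the eigenvalues by increasing
slope, then
\begin{equation}\label{eq:U}
U_i\equiv\prod_\tau\Delta_i(g_\tau)\pmod\varpi .
\end{equation}
Adjoining these $U_i$ to $B$ gives a finite local $B$-algebra which is a domain, and
whose spectrum maps to $X^h$. Thus \eqref{eq:U} defines a map $\Spec B/\varpi\to X^h$.
Its image lies in a component which contains a refinement of $\rho_g$ for every lift
$g$ of $\bar g$. We call the boundary points obtained from this map
\emph{Fontaine--Laffaille}.

When $n=2$, call a sum of two crystalline characters \emph{mixed} if each of the two
has the larger weight at some embedding. This means that some $g_\tau$ is antidiagonal.
Replacing the upper left zeros of the antidiagonal matrices by positive powers of $T$
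gives a Fontaine--Laffaille boundary point.

\begin{lem}\label{lem:rank2}
Let $K$ be unramified and $n=2$. Let $y$ and $y'$ be Fontaine--Laffaille boundary
points of types $h$ and $h'$, possibly for different $\rhobar$. For large $L$, their
restrictions lie on a common component of $X^{h'}_L$. In particular, two mixed sums of
the same type, with weights in $[0,p-2]$, are equivalent under $\sim$.
\end{lem}

\begin{proof}
We first show that $y$ lies on $X^{h''}_L$ for any type $h''$ and large $L$. Let
$f=[K:\Q_p]$. On a neighbourhood of $y$ in $\Spa R^\square[[U]]$, define $\delta_i$ by
$\delta_i(\varpi_K)=U_i/U_{i-1}$, and on units by $\prod_\tau\tau^{-h''_{\tau,i}}$
times the Teichm\"uller character which makes it agree with the given $\delta_i$ at
$y$. Every component of $R^\square$ has dimension at least $5+4f$, so the local ring of
this neighbourhood at $y$ has Krull dimension at least $6+4f$.

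Let $Z$ be the locus where $\det D=\cR(\delta_1\delta_2)$ and
$H^0(D\otimes\delta_1^{-1})\ne0$. Since $\mu_p\not\subset K$, the first condition is
given by $f+1$ equations. For the same reason, $D_y\otimes\delta_1^{-1}$ has
$(h^0,h^1,h^2)=(1,2f+1,0)$, so near $y$ the second is given by $2f+1$ equations. Thus
the local ring of $Z$ at $y$ has Krull dimension at least $4+f=d$.

On the other hand, Lemma~\ref{lem:flag} applies to the reduced special fibre of $Z$.
The analytic locus of $\Spa k[[x_1,\dots,x_N]]$ has local rings of dimension $N-1$ at
its closed points. So by the Jacobian criterion the special fibre of $Z$ has local
dimension at most $d-1$ at $y$. Hence $Z$ has a horizontal component through $y$.

At its points of characteristic zero close to $y$, the valuation of $U_1$ is positive
and as small as we please. As $D$ is \'etale, the map $\cR(\delta_1)\to D$ is then
saturated. So $D$ is an extension of $\cR(\delta_2)$ by $\cR(\delta_1)$, and it is de
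Rham because $h''_{\tau,1}<h''_{\tau,2}$ (see \cite{Nak}). It becomes semistable over
any $L$ which kills the Teichm\"uller characters. It is then crystalline, because its
two slopes do not differ by an integer. These points are Zariski dense in the
component, so $y\in X^{h''}_L$.

Now take $h''=(0,1)$, with $\rhobar|_{G_L}$ trivial. We claim that the locus
$\{\varpi=0,\ U_1\ne0\}$ of $X^{h''}_L$ is irreducible. Over an ordinary component,
$U_1$ is divisible by $p$, so this locus is empty there. Kisin's resolution of the
Barsotti--Tate lifting ring is projective and normal, has normal special fibre, and is
an isomorphism on generic fibres \cite[\S2.4]{Kis09}. Its non-ordinary part $\cG$ is
connected \cite{Gee,Imai}, so the special fibre of $\cG$ is irreducible. The trace $a$
of Frobenius is a function on $\cG$ by normality, and $U_1$ is a root of a polynomial
congruent to $X^2-aX$ modulo $\varpi$. So our locus is the image of the open subset
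$a\ne0$ of the special fibre of $\cG$, with $U_1=a$. This proves the claim.

The closure of this locus contains $y$ and $y'$. By Proposition~\ref{prop:smooth}(2),
applied at $y$ to the types $(0,1)$ and $h'$, it is contained in $X^{h'}_L$. This
proves the first assertion. The second follows by taking $h=h'$, since the component
through each of $y$, $y'$ is unique.
\end{proof}

\begin{defn}
Potentially crystalline representations $\rho_0$ and $\rho_1$ of types $h_0$ and $h_1$
are \emph{linked} if, for large $L$, there is a very general boundary point
$y\in X^{h_0}_L\cap X^{h_1}_L$ such that, for $j=0,1$, the component of $X^{h_j}_L$
through $y$ contains a refinement of $\rho_j|_{G_L}$.
\end{defn}

This depends only on the classes of $\rho_0$ and $\rho_1$ under $\sim$.

\begin{prop}\label{prop:linked}
Let $\theta$, $\theta'$ be crystalline characters of $G_{\Q_{p^2}}$ with weights
$(0,1)$ and $(1,0)$. Let $K\supset\Q_{p^2}$ be unramified and $m\ge2$. For $j=0,1$, let
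$s_j$ be an $m$-dimensional crystalline representation of $G_K$ with distinct weights
in $[0,b_j-1]$, where $2b_j<p$. Then the two representations
$\rho_j=s_j\otimes(\theta^{b_j}\oplus\theta'^{\,b_j})$ are linked.
\end{prop}

\begin{proof}
We may assume that $[K:\Q_p]\ge4$ and that $s_j$ is a sum of characters. Then $\rho_j$
is a sum of two families of $m$ characters. At half of the embeddings the first family
has the $m$ smallest weights, and at the others it has the $m$ largest.

Fix an embedding $\tau_0$. Two characters from different families form a mixed sum,
whatever their weights at $\tau_0$. By Lemma~\ref{lem:rank2}, we can exchange their
weights at $\tau_0$ without changing the class of $\rho_j$. These transpositions
generate $S_{2m}$, so in particular we can reorder the weights at $\tau_0$ within each
family. Doing so for each embedding in turn gives
\[\rho_j\sim B_{j,1}\oplus\dots\oplus B_{j,m},\]
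where $B_{j,i}$ is a mixed sum which carries the $i$th and $(m+i)$th weights of
$\rho_j$ at every embedding.

Let $\bar g$ be the reduction of the tuple attached to $\bigoplus_iB_{1,i}$. Each
$\bar g_\tau$ is either diagonal or of the form
$\left(\begin{smallmatrix}0&*\\ *&0\end{smallmatrix}\right)$, with diagonal
$m\times m$ blocks $*$. Say that the second case occurs $\nu\ge1$ times. In that case
replace the upper left block by a matrix $P_\tau\in TM_m(k[[T]])$. Up to units,
$\Delta_i(g_\tau)$ is then $\Delta_i(P_\tau)$ for $i\le m$, and $\Delta_{m+i}(g_\tau)$
is the trailing principal minor of $P_\tau$ of size $m-i$. Fix $N>2m+\nu$. Take
$P_\tau=T\cdot1$ for all but one of these $\tau$, and for the last take
$P_\tau=\diag(T^{N3^i-\nu+1})_i\cdot P'$.

The choice $P'=1$ gives a boundary point $y'$ with $a_i=-a_{m+i}=N3^i$ for
$1\le i\le m$. It is general, by the uniqueness of expansions in base $3$ with digits
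$0,\pm1$. It is a direct sum of Fontaine--Laffaille boundary points attached to the
$B_{1,i}$. By Lemma~\ref{lem:rank2}, over large $L$ the $i$th summand also lies on a
component containing a refinement of $B_{0,i}$. Taking direct sums, we see that
$y'\in X^{h_j}_L$ for $j=0,1$, and that the component $Z_j$ through $y'$ contains a
refinement of $\rho_j|_{G_L}$. By Proposition~\ref{prop:smooth}, $Z_0\cap Z_1$ contains
the component through $y'$ of the special fibre of $X^{h_1}_L$. So it contains every
Fontaine--Laffaille boundary point attached to $\bar g$.

It remains to find one of these which is very general. Let $P'$ have first row
$(x_1,\dots,x_m)$ and $i$th row $e_i-e_{i-1}$ for $i\ge2$. Its proper trailing minors
are $1$, and $\Delta_i(P')=x_1+\dots+x_i$. Choose the $x_i$ so that these leading
minors are $T,T^2,\dots,T^{m-1},1$. This adds $(1,\dots,1,1-m)$ to $(a_1,\dots,a_m)$
and leaves the other $a_i$ unchanged. The resulting point is very general.
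\end{proof}

\section{Families of Galois representations}\label{sec:family}
\subsection{}
In this section we show that prescribed local families can be globalized in a patched
deformation space. Let $F$ be a CM field, let $p>n\ge2$, and let $S$ be a finite set of
finite places containing those above $p$. Let $\rho_0,\rho_1:G_{F,S}\to\GL_n(\cO)$ have
the same reduction $\rhobar$. We assume that $\rhobar$ is semisimple, is trivial on
$G_{F_v}$ for $v\in S$, and has a homothety of order greater than $1$. We also assume:
\begin{itemize}
\item[$(*)$] $\rho_0$ and $\rho_1$ are absolutely irreducible on
$G_{F(\zeta_{p^\infty})}$, and $\rho_0(\gamma)$ has distinct eigenvalues for $\gamma$
in a dense subset of $G_{F(\zeta_{p^\infty})}$.
\end{itemize}

Let $A=(\widehat\bigotimes_{v\in S}R_v^\square)[[z]]$, with maximal ideal $\m$. Let
$x_j:A\to\cO$ be given by the restrictions of $\rho_j$ and by $z\mapsto j\varpi$. Put
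$I=\ker x_0\cap\ker x_1$. Then $A/I=\cO\times_k\cO$, so $(\rho_0,\rho_1)$ is a
representation $\rho_I$ over $A/I$. Fix also a local homomorphism $y:A\to k[[T]]$ with
$y(\m)\ne0$.

For a CM extension $F'/F$, let $S'$ be the set of places above $S$, and put
$R^\loc=\widehat\bigotimes_{v\in S'}R_v^\square$. Restriction gives a map
$R^\loc\to A$. (The decomposition group at a place of $S'$ is conjugate, by some
$\gamma\in G_F$, into one at a place of $S$. We conjugate the restricted representation
correspondingly by a lift of $\rho_I(\gamma)$.)

Let $Q$ be a set of $q$ places $w\notin S'$ with $q_w\equiv1\pmod p$. Choose Frobenius
lifts $\phi_w$ and generators $u_w$ of tame inertia. Let $R_Q$ classify the following
data: a lift $\rho$ of $\rhobar$ to $G_{F',S'\cup Q}$; matrices $g_v$ with trivial
reduction, for $v\in S'\cup Q$; and elements $s_{w,i}$ of the maximal ideal, such that
\begin{equation}\label{eq:tw}
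\rho(u_w)=f_w(\rho(\phi_w)),\qquad f_w(X)=1+\sum_{i=0}^{n-1}s_{w,i}X^i
\qquad(w\in Q).
\end{equation}
This is an $R^\loc$-algebra, by means of the representations
$g_v\rho|_{G_{F'_v}}g_v^{-1}$. Put
\[g=(n^2+n)q+n^2-n^2[F'^+:\Q].\]

Fix a non-principal ultrafilter on the positive integers. Given ordered sets $Q_M$ of a
fixed size $q$, the rings $R_{Q_M}$ have bounded embedding dimension. We let $R_\infty$
be the inverse limit over $j$ of the ultraproducts of their quotients by the $j$th
power of the maximal ideal.

\begin{prop}\label{prop:family}
There is a layer $F_1$ of the cyclotomic $\Z_p$-extension of $F$ with the following
property. Let $F'$ be an auxiliary extension of $F_1$ whose completions at a certain
finite set of primes are large. Then there are sets $Q_M$ of a fixed size, with
$q_w\equiv1\pmod{p^M}$ for $w\in Q_M$, and an $R^\loc$-algebra map $\xi:R_\infty\to A$,
such that:
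\begin{enumerate}
\item $x_j\circ\xi$ is the point given by $\rho_j|_{G_{F'}}$, $g_v=1$ and $s_{w,i}=0$;
\item at each of $x_0\circ\xi$ and $y\circ\xi$, the matrices $\rho(\phi_w)$ have
distinct eigenvalues and span $M_n(\kappa)$, and
$\dim_\kappa\Der_{R^\loc}(R_\infty,\kappa)=g$.
\end{enumerate}
The sets $Q_M$ may be chosen inside any given set of places of density one.
\end{prop}

\begin{proof}
\emph{An approximate family.}
Let $\cG\subset\GL_n(A)$ be the inverse image of $\rho_I(G_{F(\zeta_{p^\infty})})$. Its
$A$-span contains $IM_n(A)$, and by Burnside's theorem it is everything after
localizing at $x_0$ or $x_1$. So it contains $\m^cM_n(A)$ for some $c\ge1$. The
elements of $\cG$ with distinct eigenvalues at $x_0$ form a dense open set by $(*)$.
The same holds at $y$, since $y(I)\ne0$. Submodules of $M_n(A)$ are closed. Hence there
are $\gamma_1,\dots,\gamma_t\in\cG$, with distinct eigenvalues at both points, whose
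span contains $\m^cM_n(A)$.

Choose $j_0>2c$ such that $j_0-c$ exceeds the valuations of the discriminants of the
$\gamma_i$ at $x_0$ and $y$. By the Artin--Rees lemma, choose $a\ge j_0$ with
$I\cap\m^a\subset I\m^{j_0}$.

The cyclotomic $\Z_p$-extension of $F$ has $p$-cohomological dimension at most $1$, and
it is Hilbertian. So every finite embedding problem over it whose kernel is a $p$-group
has a surjective solution. (Filter the kernel by characteristic subgroups with abelian
quotients, and use Ikeda's theorem; see \cite[\S\S16.4, 16.11]{FJ}.) Apply this to the
problem of lifting $\rho_I$ from $A/(I+\m^a)$ to $A/\m^a$. The solution is defined over
some layer $F_1$, and gluing it to $\rho_I$ gives
\[\rho_a:G_{F_1}\to\GL_n(A/(I\cap\m^a)).\]
As $[F(\zeta_p):F]$ is prime to $p$, the group $\rho_a(G_{F_1(\zeta_{p^\infty})})$ is
the whole image of $\cG$.

Take $F'$ with completions so large that $\rho_a|_{G_{F'}}$ is unramified outside $S'$,
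and that at places of $S'$ both $\rho_a$ and the local representations over $A$ are
trivial modulo $\m^a$. At those places the two agree modulo $I$, and hence modulo
$I\cap\m^a$. So for every $Q$, the data $(\rho_a,g_v=1,s_{w,i}=0)$ define an
$R^\loc$-algebra map $R_Q\to A/(I\cap\m^a)$.

\emph{The equations.}
Because of the homothety, $H^0(G_{F'},\ad\rhobar(1))=0$. Put
$r=h^1(G_{F',S'\cup Q},\ad\rhobar(1))$, which is bounded in terms of $q$. By the usual
obstruction theory and Poitou--Tate duality (cf.\ \cite[\S2.2]{CHT}), the ring
classifying $(\rho,(g_v))$ has a presentation over
$\widehat\bigotimes_{v\in S'\cup Q}R_v^\square$ with $r+n^2-n^2[F'^+:\Q]$ variables and
$r$ relations. At $w\in Q$, the solutions of \eqref{eq:tw} are parametrized by the
$n^2+n$ variables $\rho(\phi_w)$ and $s_{w,i}$, subject only to
$f_w(\rho(\phi_w))^{q_w-1}=1$. Thus
\[R_Q\widehat\otimes_{R^\loc}A=A[[X_1,\dots,X_{g+r}]]/(e_1,\dots,e_r,\mathfrak e),\]
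where $\mathfrak e$ is generated by these last relations. If all
$q_w\equiv1\pmod{p^M}$, then $\mathfrak e$ lies in the $M$th power of the maximal
ideal. We assume that $M>c$.

Let $X^0\in\m A^{g+r}$ lift the point $\rho_a$, and let $C$ be the cokernel of the
Jacobian $A^{g+r}\to A^r$ of $e=(e_i)$ at $X^0$. For $j\le c+1$, put $N=A/\m^j$, with
Pontryagin dual $N^\vee$. The kernel of the Jacobian on $N^{g+r}$ is the relative
tangent space with values in $N$. It consists of a cocycle $z$ in
$\ad\rho_a\otimes N$, trivializations of $z$ at $S'$, frames at $Q$, and elements
$s_{w,i}\in N$ with $z(u_w)=\sum_is_{w,i}\rho_a(\phi_w)^i$. By the Greenberg--Wiles
formula its length is $g\cdot\len N+\len H_j$, where the dual Selmer group is
\[H_j=\{z\in H^1(G_{F',S'},\ad\rho_a(1)\otimes N^\vee):
\tr(z(\phi_w)\rho_a(\phi_w)^i)=0\text{ for }w\in Q,\ 0\le i<n\}.\]
Therefore $\len C/\m^jC=\len H_j$. The vanishing of $H^0$ gives $H_c=H_{c+1}[\m^c]$. So
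if $\m^cH_{c+1}=0$, then $\m^cC=\m^{c+1}C$, and hence $\m^cC=0$.

\emph{The primes.}
Take $j=c+1$. Let $z$ be one of the finitely many classes in
$H^1(G_{F',S'},\ad\rho_a(1)\otimes N^\vee)$ with $\m^cz\ne0$. Let $F_M/F'$ be cut out
by $\rho_a\bmod\m^a$ and $\zeta_{p^M}$. The prime-to-$p$ part of a homothety is central
in $\Gal(F_M/F')$, and it acts on the coefficients by a scalar which is not $1$ modulo
$\m$. Hence restriction of classes to $G_{F_M}$ is injective, and $\m^cz(\tau)\ne0$ for
some $\tau\in G_{F_M}$. It follows that $\tr(z(\tau)\gamma_i)\ne0$ for some $i$.

Choose $\gamma\in G_{F'(\zeta_{p^\infty})}$ with $\rho_a(\gamma)\equiv\gamma_i$. Since
$z(\tau\gamma)=z(\tau)+z(\gamma)$, the function $\tr(z(\cdot)\rho_a(\cdot))$ is
non-zero at $\gamma$ or at $\tau\gamma$. By the Chebotarev theorem there is a place $w$
with $q_w\equiv1\pmod{p^M}$ and $\rho_a(\phi_w)\equiv\gamma_i\pmod{\m^a}$ which
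excludes $z$ from $H_{c+1}$. Let $Q_M$ consist of one such place for each $z$, and of
one further place for each $\gamma_i$, satisfying the same two congruences. Its size
does not depend on $M$, and $\m^cC=0$.

\emph{Newton's method.}
The rest is Tougeron's implicit function theorem. We have $e(X^0)\in I\m^{j_0}A^r$.
Suppose that $X\equiv X^0\pmod{\m^{c+1}}$ and that $e(X)\in I\m^jA^r$ with $j\ge j_0$.
By Nakayama's lemma the image of the Jacobian at $X$ still contains $\m^cA^r$. So we
can change $X$ by an element of $I\m^{j-c}A^{g+r}$ to achieve
$e(X)\in I\m^{2j-2c}A^r\subset I\m^{j+1}A^r$. In the limit we obtain a zero of $e$
congruent to $X^0$ modulo $I\m^{j_0-c}$. It defines a map $R_{Q_M}\to A/\m^M$.

Let $\xi$ be the limit of these maps along the ultrafilter. The congruence with $X^0$
gives (1) and the assertions about the $\rho(\phi_w)$. The relations $\mathfrak e$
disappear in the limit, and the cokernel of the limiting Jacobian is still killed by
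$\m^c$. So this Jacobian is surjective at $x_0$ and $y$, which completes (2).
\end{proof}

\section{Automorphy lifting}\label{sec:lifting}
\subsection{}
In this section we prove the following theorem, in which the residual representation
may be reducible.

\begin{thm}\label{thm:alt}
Let $F$ be a CM field and $p>n\ge2$. Let $\rho_0,\rho_1:G_F\to\GL_n(\Qpbar)$ be
continuous and unramified almost everywhere. Assume that:
\begin{enumerate}
\item $\rhobar_0\cong\rhobar_1$, and this representation $\rhobar$ has a homothety of
order greater than $2n$;
\item condition $(*)$ of Section~\ref{sec:family} holds;
\item at each $v|p$, $\rho_0$ and $\rho_1$ are potentially crystalline with distinct
weights, and are linked;
\item $\rho_0$ is automorphic, and its Weil--Deligne representation at every finite
place is pure.
\end{enumerate}
Then $\rho_1$ is automorphic.
\end{thm}

\subsection{Base change}
Let $\sigma$ be the homothety. Twist both representations by a Dirichlet character of
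large prime order and new prime conductor, and adjust $\sigma$ accordingly. In this way
we may assume that no two eigenvalues of
$\rhobar\oplus\rhobar^{c,\vee}\epsbar^{1-2n}$ at a conjugate of $\sigma$ have ratio
$\epsbar(\sigma)$. Choose lattices in $\rho_0$ and $\rho_1$ with reduction $\rhobar$,
and let $h_0$, $h_1$ be their types.

After a solvable auxiliary extension, we may assume that each $F_v$ with $v|p$ is large
in the sense of Section~\ref{sec:local}, and that the $\rho_j$ are crystalline there.
We may also assume that, at each place $v$ of a finite set $R$ containing the other
ramified places, inertia acts unipotently, $\rhobar$ is trivial and
$q_v\equiv1\pmod p$. Let $S=R\cup\{v|p\}$. Define $y:A\to k[[T]]$ by the boundary
points of hypothesis (3) at $v|p$, by the trivial representation at $v\in R$, and by
$z\mapsto0$.

Apply Proposition~\ref{prop:family} with $F'/F_1$ solvable. We include in $F'$ a cyclic
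quintic field in which $p$ splits, and suitable imaginary quadratic fields, and we
choose the $Q_M$ suitably. We can then assume the following.
\begin{itemize}
\item[(a)] Each rational prime which ramifies in $F'$, or lies below $S'$ or some
$Q_M$, splits in an imaginary quadratic subfield of $F'$.
\item[(b)] Each $p$-adic place of $F'^+$ has local degree less than
$\frac14[F'^+:\Q]$.
\item[(c)] There are distinct odd primes $\ell$, $\ell'$, not below $S'$ or any $Q_M$,
whose Frobenius in the Galois closure of $F'(\rhobar,\zeta_p)$ is $\sigma$.
\end{itemize}
By (c), $\ell$ splits completely in $F'$, the order of $\GL_{2n}(\F_\ell)$ is prime to
$p$, and $\rhobar\oplus\rhobar^{c,\vee}\epsbar^{1-2n}$ is generic at all places above
$\ell$. Also, every lift of $\rhobar$ is unramified above $\ell'$.

Let $R'$ be the set of places above $R$. For $v\in R'$, let
$\chi_{v,1},\dots,\chi_{v,n}$ be characters of $k(v)^\times$ of order dividing $p$. We
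use two choices: $\chi=1$, and a choice $\chi=\chi_*$ in which the characters are
distinct for each $v$. Let $R^\chi$ be the completed tensor product, over $v\in R'$, of
the rings classifying lifts on which inertia has characteristic polynomial
$\prod_i(X-\chi_{v,i})$. The following facts are due to Taylor \cite{Tay}; see also
\cite[\S6.2]{ACC}. Both rings have pure dimension $1+n^2|R'|$, their components are
horizontal and geometrically irreducible, and they agree modulo $\varpi$. The spectrum
of $R^{\chi_*}$ is irreducible. Each generic point of the special fibre of $R^1$ lies
on a unique component of $R^1$.

Adjoin to $R_\infty$ the variables $U=(U_{v,i})_{v|p}$. For $h\in\{h_0,h_1\}$, let
$R(h)$ be the quotient of $R_\infty[[U]]$ cut out by the schemes $X^h_\st$ at the
places above $p$. Let $R(h,\chi)$ be its quotient cut out by $R^\chi$. The expected
dimension of this ring is
\[d_\infty=1+n^2|S'|+n(n-1)[F'^+:\Q]+g.\]

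For $j=0,1$, form the completed product of the following spaces over $F$: the components
of $X^{h_j}$ through $y$, for $v|p$; components of the unipotent lifting rings through
$\rho_j$, for $v\in R$; and $\Spec\cO[[z]]$. This product is irreducible, and by $\xi$
and restriction it maps to $\Spec R(h_j,1)$. We obtain points of $R_\infty[[U]]$, again
denoted by $x_0$, $x_1$ and $y$, such that
\begin{equation}\label{eq:join}
\text{$x_j$ and $y$ lie in a common irreducible subset of $\Spec R(h_j,1)$, for
$j=0,1$.}
\end{equation}

\subsection{Local-global compatibility}
We use the locally symmetric spaces $X_K$ for $\GL_n/F'$ and the conventions of
\cite[\S2.2]{ACC}. Let $K_v$ be the Iwahori subgroup $I_v$ for $v\in S'$, the principal
congruence subgroup for $v|\ell'$, and $\GL_n(\cO_{F'_v})$ otherwise. For $w\in Q$, let
$\Delta_w$ be the maximal $p$-quotient of $k(w)^\times$, and put
$I_{w,1}=\ker(I_w\to\Delta_w^n)$. Let $K(Q)$ be obtained from $K$ by replacing $K_w$
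with $I_{w,1}$ for $w\in Q$.

Let $V(h,\chi)$ be the usual lattice in the algebraic representation corresponding to
$h$, twisted by $\chi^{-1}$ at $R'$. For $v|p$, we let $U_{v,i}$ act by the usual
integrally normalized Iwahori operator, multiplied by the unit
$\epsilon(\Art\varpi_v)^{-i(i-1)/2}$ so as to match Section~\ref{sec:local}. For
$w\in Q$, let $t_{w,1},\dots,t_{w,n}$ be the standard characters of the Weil group with
values in the Hecke algebra of $I_{w,1}$. All cohomology will be localized at
$\rhobar$, and at $U_{v,i}=0$ $(i<n)$, $U_{v,n}=1$.

We need the following case of the compatibility theorems for torsion classes of
A'Campo, Hevesi, Thorne and Whitmore \cite{AHTW1} at $p$, and of Hevesi \cite{Hev} away
from $p$. See also \cite[\S4]{AHTW2}, where they are combined.

\begin{thm}\label{thm:lgc}
Let $Q$ be empty or one of the $Q_M$. Let $\T$ be the algebra of endomorphisms of
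$H^*(X_{K(Q)},V(h,\chi)/\varpi^b)$ generated by the unramified Hecke operators, the
$U_{v,i}$, and the integral central Hecke operators at $p$ and $Q$. Then there are an
ideal $J\subset\T$ with $J^N=0$ and a continuous determinant $\mathsf D$ of $G_{F'}$
over $\T/J$, lifting that of $\rhobar$, with the following properties.
\begin{enumerate}
\item Outside $S'$, $Q$ and $\ell'$, it is unramified, with the usual Hecke
polynomials.
\item At $v\in R'$, inertia has characteristic polynomial $\prod_i(X-\chi_{v,i})$. At
$w\in Q$, an element $\gamma$ of the Weil group has characteristic polynomial
$\prod_i(X-t_{w,i}(\gamma))$.
\item It is semistable at $p$, with weights in a fixed interval, in the
Cayley--Hamilton sense of \cite{WWE} and \cite[\S3]{AHTW2}.
\item At $v|p$, it factors through the $\cO$-flat quotient of the local
pseudodeformation ring which parametrizes semistable representations of type $h$. After
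multiplication by a fixed power of $p$, the coefficients of the characteristic
polynomial of Frobenius on $D_\st$ map to the corresponding central Hecke operators.
\end{enumerate}
The integer $N$, the interval and the power of $p$ are independent of $b$ and $Q$.
\end{thm}

Those papers make no irreducibility assumption on $\rhobar$, and obtain their
conclusions at $p$ up to torsion for a bounded power of a Hecke operator at $\ell$.
Conditions (a) and (b) give their hypotheses on the field, and (c) ensures that this
operator is a unit after our localization.

\subsection{Patching}
Put $\cS=\cO[[s_{w,i}]]$, a power series ring in $nq$ variables. Fix $M$, and put
$b=\lfloor M/2\rfloor$ and $\cS_b=\cS/\m_\cS^b$. Let $\cH$ be the tensor product, over
$w\in Q_M$, of the Hecke algebras of the $I_{w,1}$ with coefficients in $\cO/\varpi^b$.

The factor at $w$ has an Iwahori--Matsumoto presentation \cite{Vig}. It has a basis
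indexed by the group $W_w=(\Z\times\Delta_w)^n\rtimes S_n$, subject to the braid
relations and to the quadratic relations $T_\alpha^2=q_w+c_\alpha T_\alpha$, where
$c_\alpha=\sum_{x\in k(w)^\times}\alpha^\vee(x)$. So a $W_w$-module which is killed by
$q_w-1$ and by the $c_\alpha$ is a module for this factor. Let $W_w$ act on the right
on
\[\cM=\cS_b[Y_{w,i}^{\pm1}:w\in Q_M,\ 1\le i\le n]\]
as follows. The group $S_n$ permutes the variables. The elements $\phi_w$ and $u_w$ of
the $i$th copy of $\Z\times\Delta_w$ multiply by $Y_{w,i}$ and by $f_w(Y_{w,i})$. In
$\cM$ we have $p^b=0$ and $f_w(Y_{w,i})^{p^b}=1$. As $p^{2b}$ divides $q_w-1$, the
$c_\alpha$ act by zero, and $\cM$ is an $\cH$-module. Define
\[P_M(h,\chi)=\cM\otimes^{\mathbf L}_{\cH}R\Gamma(X_{K(Q_M)},V(h,\chi)/\varpi^b).\]

Put $\Delta=\prod_w\Delta_w^n$. The algebra $\cH$ is free over $(\cO/\varpi^b)[\Delta]$,
and its module of $\Delta$-coinvariants is the Iwahori--Hecke algebra. The module
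$\cM/(s)$ is the summand of the latter cut out by the idempotent of
$\prod_w\GL_n(\cO_{F'_w})$, which exists because $p>n$. Since $\Delta$ acts freely on
$X_{K(Q_M)}$, it follows that
\begin{equation}\label{eq:control}
P_M(h,\chi)\otimes^{\mathbf L}_{\cS_b}\cS_b/(s)\cong R\Gamma(X_K,V(h,\chi)/\varpi^b).
\end{equation}
In particular, $P_M(h,\chi)$ is a perfect complex of $\cS_b$-modules whose minimal
model has ranks independent of $M$.

A Hecke operator which kills $H^*(X_{K(Q_M)},V(h,\chi)/\varpi^b)$ acts nilpotently on
$P_M(h,\chi)$, with bounded exponent. So Theorem~\ref{thm:lgc} holds, with a larger
$N$, for the Hecke algebra of $P_M(h,\chi)$. By part (2) and the definition of $\cM$,
the trace of $\mathsf D$ then satisfies
\begin{equation}\label{eq:trace}
\tr\big((u_w-f_w(\phi_w))\phi_w^i\big)=0\qquad(i\ge0).
\end{equation}

The determinant $\mathsf D$ factors through the Galois group $G_M$ over $F'$ of the
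maximal pro-$p$ extension of $F'(\rhobar)$ unramified outside $S'$, $Q_M$ and $\ell'$.
These groups have a bounded number of generators. Choose surjections $\Phi\to G_M$ from
a fixed finitely generated free profinite group. We do this so that fixed basis
elements map to the $\phi_w$, to the $u_w$, and to fixed generators of the
decomposition groups at $S'$. Along the ultrafilter, $\rhobar|_\Phi$ is constant. Let
$R_\Phi^{\mathrm{ps}}$ and $R_\Phi^\square$ be its pseudodeformation and lifting rings,
and put
\[\cP=R_\Phi^{\mathrm{ps}}\widehat\otimes\cS[[U]],\qquad
\cP^\square=R_\Phi^\square\widehat\otimes\cS[[U]][[g_v-1:v\in S'\cup Q]].\]
Then $R_\infty[[U]]$ is a quotient of $\cP^\square$. Over the absolutely irreducible
locus, representations form a $\mathrm{PGL}_n$-torsor over determinants \cite{Che}. So
on this locus, which contains $x_0$ and $y$, the map $\cP\to\cP^\square$ is flat of
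relative dimension $e=n^2-1+n^2(|S'|+q)$. With $l_0=n[F'^+:\Q]-1$, we have
\begin{equation}\label{eq:num}
d_\infty=1+nq-l_0+e.
\end{equation}

Patching along the ultrafilter, as in \cite[\S6.4]{ACC}, gives perfect complexes
$P_\infty(h,\chi)$ of $\cS$-modules. By \eqref{eq:control}, they reduce to
$R\Gamma(X_K,V(h,\chi))$ modulo $(s)$. Each has a Hecke algebra which is finite over
$\cS$ and which, modulo a nilpotent ideal, receives a map from $\cP$. So its cohomology
has a finite filtration by finite $\cP$-modules, and we use this filtration to define
supports and lengths. Let $Z(h,\chi)\subset\Spec\cP^\square$ be the inverse image of
the support.

\begin{lem}\label{lem:support}
Every horizontal component of $Z(h,\chi)$ through $x_0$ or $y$ lies in
$\Spec R(h,\chi)$. Every vertical component through $y$ has dimension less than
$d_\infty$.
\end{lem}

\begin{proof}
We work on the open set where the $\rho(\phi_w)$ have distinct eigenvalues and span the
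matrix algebra. If $\gamma\in\ker(\Phi\to G_M)$, the functions
$\tr((\gamma-1)\phi_w)$ vanish at level $M$. On our open set, the entries of
$\rho(\gamma)-1$ are linear combinations of these functions, with coefficients
independent of $M$ and $\gamma$. So $Z(h,\chi)$ lies in the limit of the lifting spaces
of the groups $G_M$. In that limit $\rho(u_w)$ commutes with $\rho(\phi_w)$, and then
\eqref{eq:trace} implies \eqref{eq:tw}. Thus $Z(h,\chi)$ lies in
$\Spec R_\infty[[U]]$ on this open set. It satisfies the conditions at $R'$ by
Theorem~\ref{thm:lgc}(2).

Consider one of its $\Qpbar$-points. The representation there is irreducible. So by
Theorem~\ref{thm:lgc}(3) it is torsion semistable, with bounded weights, modulo every
power of $p$ (cf.\ \cite[\S2]{NT}). It is therefore semistable by \cite{Liu}. By
part (4), it has type $h$ and the $U_{v,i}$ come from a refinement. This proves the
first claim.

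For $v|p$, the local representation at $y$ is absolutely irreducible by
Proposition~\ref{prop:smooth}(3). So near $y$ the local lifting ring is flat over the
local pseudodeformation ring. The inverse image of the $\cO$-flat quotient in
Theorem~\ref{thm:lgc}(4) is therefore, near $y$, the semistable lifting space of type
$h$. Its special fibre has dimension $d_{F'_v}$. By Proposition~\ref{prop:family}(2)
and Lemma~\ref{lem:jac}, the image in $\Spec R_\infty$ of a vertical component through
$y$ has dimension at most $d_\infty-1$. The component is finite over this image,
because the $U_{v,i}$ are integral over $\cS$.
\end{proof}

\subsection{The proof of Theorem~\ref{thm:alt}}
We begin at $x_0$. Let $\pi_0$ correspond to $\rho_0|_{G_{F'}}$. By purity and
local-global compatibility, $\pi_0$ has $K$-fixed vectors, and at $v|p$ it is an
irreducible unramified principal series. So every refinement occurs in its Iwahori
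invariants. By the theorems of Franke and Borel--Wallach, as in the proof of
\cite[Theorem~2.4.10]{ACC}, a system of eigenvalues in $H^*(X_K,V(h,1))[1/p]$ with
irreducible Galois representation is cuspidal, and occurs only in a range of $l_0+1$
consecutive degrees. Hence $x_0\in Z(h_0,1)$. Now apply \cite[Lemma~6.2]{CGer} over the
completion of $\cS$ at $(s)$. In view of \eqref{eq:num}, it shows that $Z(h_0,1)$ has
dimension at least $d_\infty$ at $x_0$. If equality holds, it shows that
$P_\infty(h_0,1)$ has cohomology in only one degree at $x_0$.

By purity, $\rho_0$ gives a smooth point of each local lifting space at $R'$
\cite[Lemma~1.3.2]{BLGGT}. For the same reason, at $v|p$ we have
$X^{h_0}_\st=X^{h_0}$ near $x_0$, and this scheme is normal there. By
Proposition~\ref{prop:family}(2) and Lemma~\ref{lem:jac}, $\Spec R(h_0,1)_{x_0}$ is
contained in the spectrum of a normal local ring, of dimension $d_\infty$. So equality
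holds, by Lemma~\ref{lem:support}. Thus $\Spec R(h_0,1)$ has a unique component through
$x_0$, it has dimension $d_\infty$, and $P_\infty(h_0,1)$ has non-zero Euler
characteristic at its generic point. By \eqref{eq:join}, this component contains $y$.

We now localize at $y$. By Propositions~\ref{prop:smooth}(1) and \ref{prop:family}(2),
the derivations of $R(h)$ over $\widehat\bigotimes_{v\in R'}R_v^\square$ at $y$ form a
space of dimension at most $g+\sum_{v|p}d_{F'_v}$. Apply Lemma~\ref{lem:jac} to this
map, and then base change to $R^\chi$. This embeds $\Spec R(h,\chi)_y$ in a local
scheme $Y(h,\chi)$ whose components are horizontal of dimension $d_\infty$, and
correspond bijectively to those of $R^\chi$. So $Y(h,\chi_*)$ is irreducible, it has
the same special fibre as $Y(h,1)$, and each generic point of that special fibre lies
on a unique component of $Y(h,1)$.

Let $z(h,\chi)$ be the alternating sum of the $d_\infty$-dimensional cycles of the
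modules $H^i(P_\infty(h,\chi))\otimes_\cP\cP^\square_y$. By Lemma~\ref{lem:support} it
is a cycle on $Y(h,\chi)$, and we have just shown that $z(h_0,1)\ne0$. Let
$\bar z(h,\chi)$ be its intersection with the divisor $\varpi=0$. By the same lemma,
the $\varpi$-power torsion in the cohomology has dimension less than $d_\infty$. So the
kernel and cokernel of $\varpi$ on this torsion have the same cycle in dimension
$d_\infty-1$. It follows that $\bar z(h,\chi)$ is the alternating sum of the
$(d_\infty-1)$-dimensional cycles of the cohomology of
$P_\infty(h,\chi)\otimes^{\mathbf L}_\cO k$.

We claim that $\bar z(h,\chi)$ is independent of $h$ and $\chi$. Since the $F'_v$ are
large and $\chi\equiv1$, projection to the lowest weight space gives a map
$V(h,\chi)/\varpi\to k$ to the trivial coefficient system, compatible with the
$U_{v,i}$. The operator $\prod_{v,i}U_{v,i}$ kills the cohomology of its kernel. This
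is Hida's argument; see \cite[\S5.2]{ACC}. Now tensor with $\cM/\varpi$ and patch. We
obtain a Hecke equivariant map from $P_\infty(h,\chi)\otimes^{\mathbf L}_\cO k$ to a
complex which is independent of $h$ and $\chi$. The cohomology of its cone is killed by
a power of $\prod_{v,i}U_{v,i}$. This element is a unit at $y$, and the claim follows.

Distinct components of $Y(h_0,1)$ share no component of the special fibre, so
$\bar z(h_0,1)\ne0$. By the claim, $z(h_1,\chi_*)\ne0$. As $Y(h_1,\chi_*)$ is
irreducible, every component of its special fibre occurs in
$\bar z(h_1,\chi_*)=\bar z(h_1,1)$. Hence every component of $Y(h_1,1)$ occurs in
$z(h_1,1)$. So $Z(h_1,1)$ contains $\Spec R(h_1,1)_y$, and by \eqref{eq:join} it
contains $x_1$.

The $s_{w,i}$ vanish at $x_1$. By Nakayama's lemma, the system of eigenvalues of
$\rho_1|_{G_{F'}}$ therefore occurs in $H^*(X_K,V(h_1,1))[1/p]$. It is cuspidal because
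$\rho_1|_{G_{F'}}$ is irreducible, and solvable descent completes the proof.\qed

\section{Potential automorphy}\subsection{}
In this section we combine Theorem~\ref{thm:alt} with the Dwork family.

\begin{thm}\label{thm:pa}
Let $F$ be a CM field in which $p$ is unramified, and let $b$ be an integer with
$2b<p$. Let $s_1,\dots,s_t$ be continuous irreducible representations of $G_F$ over
$\Qpbar$, unramified almost everywhere. Suppose that each $s_i$ is crystalline at all
$v|p$, with distinct weights in $[0,b-1]$, and that $\sbar_i$ has a homothety of order
greater than $8\dim s_i$. Then there is a Galois CM extension $F'/F$ such that every
$s_i|_{G_{F'}}$ is irreducible and automorphic.
\end{thm}

\begin{lem}\label{lem:dwork}
Suppose given finitely many continuous semisimple representations
$\sbar:G_F\to\GL_m(\Fpbar)$, where $m$ may vary with $2\le m<p$. Over some auxiliary
extension, each $\sbar$ has an automorphic lift $s'$ such that:
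\begin{enumerate}
\item $s'$ is pure at every finite place;
\item at each $v|p$, $s'$ is equivalent under $\sim$ to a crystalline representation of
an unramified extension of $\Q_p$ with weights $0,1,\dots,m-1$;
\item $s'$ is strongly irreducible, and its image contains a regular unipotent element.
\end{enumerate}
\end{lem}

\begin{proof}
We change the local conditions in the proof of \cite[Theorem~1.1]{Qian}, and we first
recall what that proof provides. Given $\sbar$, it chooses an integer $N$ prime to $p$,
a prime of $\Z[\zeta_N]$ above $p$, and a summand $V$ of rank $m$ of the middle
cohomology of the family
\[X_1^N+\dots+X_N^N=NxX_1\cdots X_N,\qquad x\notin\mu_N\cup\{\infty\}.\]
The monodromy of $V$ at $\infty$ is regular unipotent. The fibres $V_x$ have $m$
consecutive Hodge--Tate weights, which depend only on the embedding of $\Q(\zeta_N)$.
After an auxiliary extension, the proof constructs a geometrically connected finite
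\'etale cover $\mathcal T$ of the base, a prime $p'\ne p$, and a non-empty open
condition on the $p'$-adic points of $\mathcal T$. These have the following property.
Suppose that a point of $\mathcal T$ above $x$ is defined over a further auxiliary
extension $FL$ with $L$ totally real, and satisfies the condition at all places above
$p'$. Then $V_x$ is automorphic, and its reduction is a twist of $\sbar$. The
automorphy comes from \cite[Theorem~6.1.2]{ACC} at $p'$. The condition imposed at $p$
in \cite{Qian} is used only for ordinarity at $p$, and we omit it.

Make this construction for each $\sbar$ in turn. Then apply the theorem of Moret-Bailly
\cite[Proposition~3.1.1]{BLGGT} to the product of the restrictions of scalars to $\Q$
of the curves $\mathcal T$. We impose two further conditions. Above $p$, we ask that
$x$ lie in a fixed sufficiently large local field and be close to $0$. Above a new
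prime $p''$, we ask that $x$ have negative valuation. Let $s'$ be the twist of $V_x$ by
an algebraic Hecke character, chosen to give weights $0,\dots,m-1$ and reduction
$\sbar$.

Purity away from $p$ is the weight-monodromy conjecture for hypersurfaces
\cite[Theorem~9.6]{Sch12}. At $p$ it follows from good reduction. This gives (1). At
$p$, the crystalline representation $V_x$ is congruent to $V_0$ modulo an arbitrarily
high power of $p$, over a fixed local field. So the two lie on a common component, and
(2) follows because $V_0$ is crystalline over $\Q_p(\zeta_N)$.

Above $p''$, inertia contains an element acting by a non-trivial power of the monodromy
at $\infty$. A subrepresentation of the restriction of $s'$ to an open subgroup is pure
at almost all places, so its determinant has the expected weight at every place. Above
$p''$ this is impossible for a non-zero proper subspace which is stable under the
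regular unipotent element (cf.\ \cite{TY}). This gives (3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pa}]
The characters among the $s_i$ are automorphic over every extension. Let $s$ be any of
the others, of dimension $m$, so that $2\le m\le b$. If $s$ were reducible on
$G_{F(\zeta_{p^\infty})}$, we would have $s\cong s\otimes\eta$ for a non-trivial
character $\eta$ of finite order of $\Gal(F(\zeta_{p^\infty})/F)$. But $\eta$ would be
crystalline, hence unramified at $p$, which is impossible.

Choose an imaginary quadratic field $K_0$ in which $p$ is inert, with $FK_0$ auxiliary.
Choose an algebraic character $\psi$ of $G_{K_0}$ which is crystalline at $p$ with
weights $(0,1)$. Then apply Lemma~\ref{lem:dwork} to all the $\sbar$, obtaining a field
$F_1$ and lifts $s'$. Let $\omega$ be the Teichm\"uller lift of $\bar\psi^{b-m}$, and
consider the representations of $G_{F_1}$
\[\rho_0=s'\otimes\Ind_{G_{K_0}}^{G_\Q}(\psi^m\omega),\qquad
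\rho_1=s\otimes\Ind_{G_{K_0}}^{G_\Q}\psi^b.\]
We check the hypotheses of Theorem~\ref{thm:alt}, with $n=2m<p$.

The reductions agree. Let $\sigma$ be a homothety for $\sbar$ of order greater than
$8m$, which we may take in $G_{K_0}$. Choose $\tau\in G_\Q-G_{K_0}$ which is trivial on
the Galois closure of $F(\sbar,\zeta_p)$. Then $\sigma\tau\sigma\tau^{-1}$ is a
homothety for $\rhobar_1$ of order greater than $4m$. This gives (1). Hypothesis (3)
follows from Proposition~\ref{prop:linked}. Hypothesis (4) follows from
Lemma~\ref{lem:dwork} and quadratic automorphic induction \cite{AC}.

The character $\psi/\psi^c$ has infinite order on $G_{F_1K_0(\zeta_{p^\infty})}$, and
$s$ and $s'$ are irreducible on this group. So Mackey's criterion gives the
irreducibility in $(*)$. Let $G$ be the Zariski closure of the image of $s'$, and let
$H$ be the derived group of $G^\circ$. Then $H$ contains an $\SL_2$ acting by the
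$(m-1)$st symmetric power, which is principal in $H$. Any element of $G$ can be
modified by an element of $H$ so as to centralize this $\SL_2$, so $G$ lies in the
product of $H$ and the scalars. On any open coset in $G_{F_1(\zeta_{p^\infty})}$, the
Zariski closure of the image of $\rho_0$ therefore contains $H\otimes a$, for some
$2\times2$ matrix $a$ with distinct eigenvalues. This set has elements with distinct
eigenvalues, which gives the rest of $(*)$.

Hence $\rho_1$ is automorphic. It is isomorphic to its twist by the quadratic character
of $F'=F_1K_0$ over $F_1$. By \cite{AC}, its base change to $F'$ is then the isobaric
sum of two conjugate cuspidal representations, each regular algebraic up to a twist.
Comparing Galois representations, we see that $s|_{G_{F'}}\otimes\psi^b$ is
automorphic. So $s|_{G_{F'}}$ is automorphic.
\end{proof}

\section{Irreducibility for all but finitely many primes}\subsection{}
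We can now prove our main result.

\begin{thm}\label{thm:main}
Let $F$ be a totally real or CM field, and let $\pi$ be a regular algebraic cuspidal
automorphic representation of $\GL_n(\A_F)$. Then for all but finitely many primes $p$,
and all $\iota:\Qpbar\cong\C$, the representation $r_\iota(\pi)$ is irreducible.
\end{thm}

If $F$ is totally real, there is an imaginary quadratic field $K_0$ such that the base
change of $\pi$ to $FK_0$ is cuspidal. So we may assume that $F$ is CM. It remains to
find homotheties. We write $\wt\chi$ for the weight of an algebraic Hecke character, so
that its values at Frobenius elements have absolute value $q_v^{\wt\chi/2}$.

\begin{lem}\label{lem:weights}
Suppose that $p$ is sufficiently large. Let $s$ be an irreducible summand of
$r_\iota(\pi)$, and let $\tbar$ be an irreducible constituent of
$\sbar|_{G_{\widetilde F}}$. Then $\det\tbar$ is the reduction of an algebraic Hecke
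character $\chi$ of conductor prime to $p$, with
\[\frac{\wt\chi}{\dim\tbar}=\frac{\wt\det s}{\dim s}.\]
\end{lem}

\begin{proof}
The characters $\det\tbar$ have bounded conductor away from $p$, and their
Fontaine--Laffaille weights lie in a fixed finite set. By \cite[Lemma~5.1]{CG}, which
is unaffected by the erratum, a weight which occurs for infinitely many $p$ is the
weight of an algebraic Hecke character. So there is a finite set $\mathcal C$ of
algebraic Hecke characters of $\widetilde F$ such that, for large $p$, each
$\det\tbar$ is the reduction of some $\chi\in\mathcal C$.

By a theorem of Serre (see \cite[Lemma~5.3.1]{BLGGT}), there is a finite Galois
extension $F_1/F$, containing $\widetilde F$, over which the algebraic monodromy group
$G_\iota$ of $r_\iota(\pi)\oplus\bigoplus_{\chi\in\mathcal C}\chi$ is connected for all
$p$ and $\iota$. Let $\gamma\in G_\iota$ have eigenvalues $\alpha_1,\dots,\alpha_n$ on
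$r_\iota(\pi)$, and count the pairs $(J,\chi)$ with
\begin{equation}\label{eq:rel}
\prod_{j\in J}\alpha_j=\chi(\gamma).
\end{equation}
This number is at least the number of such relations which hold identically on a
maximal torus, with equality on a dense open subset of $G_\iota$. For a Frobenius
element it is independent of $\iota$. Fix a Frobenius element $\gamma_0$ of $F_1$ for
which it is minimal. By the Chebotarev theorem, every relation \eqref{eq:rel} for
$\gamma_0$ holds identically on a maximal torus containing the semisimple part of
$\gamma_0$.

The eigenvalues of $\tbar(\gamma_0)$ are the reductions of a subset $J$ of the
eigenvalues of $s(\gamma_0)$. So \eqref{eq:rel} holds for $\gamma_0$ modulo a prime
above $p$. Only finitely many algebraic numbers are involved, so for large $p$ it holds
exactly. Hence it holds on the maximal torus.

Write $s|_{G_{F_1}}=\bigoplus_is_i$ with the $s_i$ irreducible. They are conjugate
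under $G_F$, so they have a common dimension $m$, and their determinants have a common
weight. Suppose that $j_i$ elements of $J$ belong to $s_i$. Then
$\chi^m=\prod_i(\det s_i)^{j_i}$ on the connected centre of $G_\iota$, and hence on all
of $G_\iota$. The lemma follows by taking weights.
\end{proof}

\begin{lem}\label{lem:homothety}
Suppose that $p$ is sufficiently large, and let $s$ be an irreducible summand of
$r_\iota(\pi)$. Then $\sbar$ has a homothety of order greater than $8n$.
\end{lem}

\begin{proof}
Let $\Gamma$ be the image of $G_{\widetilde F}$ in the direct sum of $\epsbar$ and the
$\Gal(\widetilde F/\Q)$-conjugates of $\sbar$. This is a semisimple representation of
dimension at most $n'=n[\widetilde F:\Q]+1$, so $\Gamma$ has no non-trivial normal
$p$-subgroup. By \cite[Theorem~0.2]{LP}, there are normal subgroups
$\Gamma_2\subset\Gamma_1$ of $\Gamma$ such that $[\Gamma:\Gamma_1]$ is bounded in terms
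of $n'$, the group $\Gamma_1/\Gamma_2$ is perfect, and $\Gamma_2$ is abelian of order
prime to $p$. The conjugation action of $\Gamma$ on $\Gamma_2$ factors through a group
of permutations of at most $n'$ characters. The product of the translates of an element
of $\Gamma_2$ under this group is central. So there is an integer $N$, independent of
$p$, such that every $N$th power in $\Gamma^{\mathrm{ab}}$ is the image of a central
element of $\Gamma$.

Let $x$ generate $\F_p^\times$, and embed its Teichm\"uller lift diagonally in
$\prod_{v|p}\cO_{\widetilde F_v}^\times$. Let $z\in\Gamma$ be central with image
$\Art(x)^{-N}$. For $\chi$ as in Lemma~\ref{lem:weights}, or any of its conjugates, the
sum of the Hodge--Tate weights is $[\widetilde F:\Q]\wt\chi/2$. So $\bar\chi(z)$ is $x$
raised to $N$ times this number. Now $z$ acts on each irreducible constituent by a
scalar. By Lemma~\ref{lem:weights}, $z^{n!}$ acts by the same scalar on all
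constituents of all conjugates of $\sbar$. Any lift of $z^{n!}$ to $G_{\widetilde F}$
is thus a homothety, and its order is at least $(p-1)/(N\,n!\,[\widetilde F:\Q])$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
After twisting $\pi$, the Hodge--Tate weights lie in $[0,b-1]$ for some $b$ independent
of $p$. Write $r=r_\iota(\pi)=s_1\oplus\dots\oplus s_t$ with the $s_i$ irreducible. By
Lemma~\ref{lem:homothety}, Theorem~\ref{thm:pa} applies for large $p$. So the $s_i$ are
irreducible and automorphic over a Galois CM extension $F'/F$, and hence over every
intermediate field $F_j$ with $F'/F_j$ solvable. We conclude by the argument of
\cite[\S5.5]{BLGGT}.

By Clozel's purity lemma \cite[Lemme~4.9]{Clo}, the numbers
$w_i=\wt(\det s_i)/\dim s_i$ and $w=\wt(\det r)/n$ are integers. The bound of Jacquet
and Shalika \cite{JS} on the Satake parameters of $\pi$ gives $|w_i-w|<1$. Thus
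$w_i=w$ for all $i$.

By Brauer's theorem, write the trivial character of $\Gal(F'/F)$ as
$\sum_jn_j\Ind_{F_j}^F\eta_j$, where $F'/F_j$ is solvable and $\eta_j$ is a character.
By \cite{JS} and \cite{Shah}, the partial $L$-function of
$s_i\otimes s_{i'}^\vee\otimes\eta_j$ over $F_j$ has order
$-\dim\Hom_{G_{F_j}}(s_{i'},s_i\otimes\eta_j)$ at $1$. Summing, and using Frobenius
reciprocity, we find that the partial $L$-function of $r\otimes r^\vee$ has a pole of
order $\dim\End_{G_F}(r)\ge t$ at $1$. This is the $L$-function of
$\pi\times\pi^\vee$, whose pole is simple. So $t=1$.
\end{proof}

\section{Irreducibility for all primes}\subsection{}
In some dimensions the exceptional primes can be removed. The next theorem covers, in
particular, all $\pi$ with $n\le5$ which are not twists of their duals.

\begin{thm}\label{thm:all}
Let $F$ and $\pi$ be as in Theorem~\ref{thm:main}. Suppose that $n$ is a prime or $4$,
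and that $\pi$ is not a twist of $\pi^\vee$ by a character. Then $r_\iota(\pi)$ is
irreducible for every $p$ and $\iota$.
\end{thm}

\begin{proof}
Let $H_\iota$ be the derived group of the identity component of the algebraic monodromy
group of $r_\iota(\pi)$. By a theorem of Hui (\cite{Hui13}, \cite[\S2]{Hui23}), the
formal character of $H_\iota$ is independent of $p$ and $\iota$. By
Theorem~\ref{thm:main}, some $r=r_{\iota_0}(\pi)$ is irreducible. As its Hodge--Tate
weights are distinct, $r$ is induced from a strongly irreducible representation $s$ of
an open subgroup.

Suppose that $\dim s=1$. Then $s$ is an algebraic Hecke character, and every
$r_\iota(\pi)$ is induced from it. Its conjugates have distinct Hodge--Tate weights, so
every $r_\iota(\pi)$ is irreducible.

Suppose that $s=r$. In dimension $4$ or in prime dimension, an irreducible connected
semisimple group is $\SL_n$ or preserves a bilinear form (see \cite[Theorem~1.6]{Katz}
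for prime dimension). In the second case $r$ is a twist of $r^\vee$, which is excluded
by strong multiplicity one. So $H_{\iota_0}=\SL_n$. Then every $H_\iota$ has rank
$n-1$, and so equals $\SL_n$.

The remaining case is $n=4$ and $\dim s=2$. Then there is a quadratic character
$\eta\ne1$ with $r_\iota(\pi)\cong r_\iota(\pi)\otimes\eta$ for all $\iota$, and
$H_\iota$ has no zero weight. If some $r_\iota(\pi)$ were reducible, it would be a sum
of two strongly irreducible representations of dimension $2$. Neither is isomorphic to
its twist by $\eta$, so twisting by $\eta$ exchanges them. They would then have the
same Hodge--Tate weights, a contradiction.
\end{proof}

\end{document}
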